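\documentclass[oneside,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Thm}[equation]{Theorem}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Conv}[equation]{Convention}
\newtheorem{Rem}[equation]{Remark}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\colim}{colim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Iw}{\mathrm{Iw}}
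\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\unit}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dper}{\mathcal D^{per}(\mathrm{Comod}_{E_0E})}

\begin{document}
\title[A linear bound for chromatic Picard groups]{A linear bound for the Picard group of Franke's comodule category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an even-periodic $p$-local Landweber exact theory of height $n$. We show that the Picard group of Franke's category of quasi-periodic $E_0E$-comodules is infinite cyclic whenever $p>(1+\sqrt2)n$, and that the same holds for $E$-local spectra. The earlier bounds, due to Heard and to Hovey--Sadofsky, are quadratic in $n$. For Franke's category a linear bound is the best possible order of growth: the group is not cyclic when $p=n+1$ is odd. The main step is a vanishing theorem for the Morava stabilizer group, proved using the Lubin--Tate and Drinfeld towers.
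\end{abstract}
\maketitle

\section{Introduction}

Chromatic homotopy theory studies $p$-local spectra one height at a time. At height $n$ one works in the category $\Sp_n$ of $E$-local spectra, where $E$ is an even-periodic $p$-local Landweber exact theory of height $n$. This category has an algebraic counterpart, Franke's category $\Dper$ of quasi-periodic complexes of $E_0E$-comodules \cite{Fra,BR}, and the two agree more and more closely as $p$ grows \cite{BSS,Pst}. Their invertible objects are known at large primes.

\begin{Thm*}[Hovey--Sadofsky \cite{HS}]
If $2p-2>n^2+n$, then $\Pic(\Sp_n)\cong\Z$.
\end{Thm*}

\begin{Thm*}[Heard \cite{Hea}]
If $2p-2>n^2+n$, then $\Pic(\Dper)\cong\Z$.
\end{Thm*}

In both cases any further invertible object would be detected in one of the groups $\Ext_{E_*E}^{2k+1,2k}(E_*,E_*)$ with $k>0$. These vanish unless $p-1$ divides $k$, and the hypothesis puts all the remaining ones above the horizontal vanishing line. Later work beyond this range, such as \cite{KKOS} and, $K(n)$-locally, \cite{CZ}, treats primes close to a quadratic bound. We know of no earlier result for general $n$ with a subquadratic bound. In Section \ref{sec:pic} we prove the following.

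\begin{thmx}\label{thm:A}
Suppose that
\begin{equation}\label{eq:range}
(p-1)(p-2n+1)\ge n^2+n,
\end{equation}
which is the case whenever $p>(1+\sqrt2)n$. Then $\Pic(\Dper)$ and $\Pic(\Sp_n)$ are infinite cyclic, generated by the suspension of the unit.
\end{thmx}

Condition \eqref{eq:range} includes the whole of the earlier range. At height $100$, for example, it replaces $p>5051$ by $p>241$. The groups that now have to vanish lie far below the vanishing line, and we compute them. Write $E_n$ for Morava $E$-theory and $\mathbb S_n$ for the Morava stabilizer group.

\begin{thmx}\label{thm:B}
Let $n\ge2$, $j\ge1$ and $p>2n+2j$. Then
\[
H^*(\mathbb S_n,(E_n)_{2j(p-1)}/I_n^\infty)=0 .
\]
Consequently $\Ext^{s,2j(p-1)}_{E_*E}(E_*,E_*)$ is $\Z/p$ for $s=1$ and zero otherwise.
\end{thmx}

Our strategy comes from Barthel--Schlank--Stapleton--Weinstein \cite{BSSW}. They use the isomorphism between the Lubin--Tate and Drinfeld towers, with integral $p$-adic Hodge theory, to compute $H^*(\mathbb S_n,(E_n)_0)$ up to torsion of an unspecified bounded exponent. (For a related method in coheight one, see \cite{BMR}.) Our groups are torsion, so the exponent is the whole question. We construct a lattice on the Drinfeld side whose coherent cohomology vanishes integrally (Sections \ref{sec:gl} and \ref{sec:dr}). Comparing it with the Lubin--Tate lattice (Section \ref{sec:lt}) shows that our groups, tensored with $\OO_C$ for a complete algebraically closed field $C$, are killed by $p^c$ for some $c<1$. Since they are defined over an unramified ring, they must be zero.

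In Section \ref{sec:small} we show that no sublinear bound is possible in Franke's category.

\begin{thmx}\label{thm:C}
If $p$ is odd and $n=p-1$, then $\Pic(\Dper)$ is not cyclic.
\end{thmx}

We do not determine the exact threshold: the primes $p>n+1$ for which \eqref{eq:range} fails are left open. The results from $p$-adic geometry that we use are stated in Appendix \ref{app}.

\section{Cohomology of general linear groups}\label{sec:gl}

We begin with two vanishing criteria for continuous cohomology modulo $p$.

\begin{Not}
Let $W$ be a free $\Z_p$-module with basis $w_1,\dots,w_h$, where $p>h+1$, and let $T$ be the diagonal torus. We give the dual basis vector $w_a^*$ the weight $e_a\in\Z^h$. The positive roots are $e_a-e_b$ for $a<b$, and $\rho=(h-1,\dots,1,0)$.

Let $\PP(W)$ be the space of lines in $W$, let $\ell=\Z_pw_1$, and let $\bar\ell=\ell/p$. The \emph{weights} of a homogeneous bundle on $\PP(W/p)$ are those of its fibre at $\bar\ell$. Thus $\OO(1)$ has weight $e_1$, and $\Omega^1$ has weights $e_b-e_1$ for $b\geq 2$. We write $P_\ell\subset P_{\bar\ell}\subset\GL(W)$ for the stabilizers of $\ell$ and $\bar\ell$.
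\end{Not}

\begin{Rem}\label{rem:lazard}
Let $\Iw=T(\F_p)\ltimes\Iw_1$ be the preimage in $\GL(W)$ of a Borel subgroup of $\GL(W/p)$ containing $T$, and let $\mathfrak n$ be the nilradical of that Borel subgroup. The index of $\Iw$ is prime to $p$. Filter $\Iw_1$ by the powers of the radical of the corresponding hereditary order. This is a $p$-valuation, since $1/h>1/(p-1)$. By Lazard \cite[III.2.3, V.2]{Laz}, the graded ring of $\F_p[[\Iw_1]]$ is the enveloping algebra of
\[
\mathfrak L=\mathfrak n\ltimes(\mathfrak{gl}_h/\mathfrak n).
\]
Here the abelian ideal is spanned by symbols of matrices congruent to $1$ modulo $p$; compare \cite{DL}.

Let $M$ be an algebraic representation of the Borel subgroup, filtered by the heights of its weights. There is then a $T(\F_p)$-equivariant spectral sequence
\[
H^*(\mathfrak L,M)\Longrightarrow H^*(\Iw_1,M),
\]
in which $\mathfrak n$ acts on $M$ in the usual way and the ideal acts trivially. It is natural for restriction to closed subgroups. As a $T$-module $\mathfrak L\cong\mathfrak{gl}_h$, so the weights of $\Lambda^*\mathfrak L^*$ have all coordinates in $[-(h-1),h-1]$.
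\end{Rem}

\begin{Lem}\label{lem:link}
Let $\mathcal V$ be a homogeneous bundle on $\PP(W/p)$ such that $R\Gamma(\GL(W),R\Gamma(\PP(W/p),\mathcal V))\ne0$. Then there are a weight $\nu$ of $\mathcal V$ and an integer $\eta$ such that $x=\nu+\rho$ satisfies
\[
\min_b x_b-(h-1)\le(p-1)\eta\le\max_b x_b,\qquad x_1+\eta\in\{0,\dots,h-1\}+p\Z .
\]
\end{Lem}

\begin{proof}
Pull $\mathcal V$ back to the full flag variety and filter it by line bundles. For some weight $\nu$, the cohomology of the corresponding line bundle has a simple subquotient $L(\lambda)$ with $H^*(\GL(W),L(\lambda))\neq0$. By strong linkage \cite[II.6.13]{Jan}, $\lambda+\rho$ is a permutation of $x$ modulo $p$, and it is dominated by the decreasing rearrangement of $x$. So every coordinate of every weight of $L(\lambda)$ lies in $[\min x_b,\max x_b-(h-1)]$.

Apply Remark \ref{rem:lazard} to the positive Borel subgroup. Some weight of $H^*(\mathfrak L,L(\lambda))$ has the form $(p-1)(\eta_1,\dots,\eta_h)$, and by the previous paragraph each $\eta_a$ satisfies the stated inequalities. The Hochschild--Serre spectral sequence of the abelian ideal shows that this weight is $\mu+\sigma$, where $\mu$ is a weight of $H^*(\mathfrak n,L(\lambda))$ and $\sigma$ is a sum of distinct positive roots.

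By the Casselman--Osborne theorem \cite{CO}, $\mu+\rho$ is a permutation of $\lambda+\rho$ modulo $p$. (Its proof applies in characteristic $p$ to the invariants $U(\mathfrak{gl}_h)^{\GL_h}$.) Hence, for some $a$,
\[
x_1\equiv(\mu+\rho)_a\equiv-\eta_a+(\rho-\sigma)_a\pmod p.
\]
Every coordinate of $\rho-\sigma$ lies in $[0,h-1]$, so $\eta=\eta_a$ works.
\end{proof}

\begin{Lem}\label{lem:para}
Let $M$ be a finite $\F_p[P_{\bar\ell}]$-module. Suppose that each weight of $T(\F_p)$ on $M$ has first coordinate congruent modulo $p-1$ to $-(h-1)-c$, for some $c$ with $0\le c<p-2h+1$. Then $R\Gamma(P_{\bar\ell},M)\to R\Gamma(P_\ell,M)$ is an equivalence. If $c\ge1$ for every weight, both sides vanish.
\end{Lem}

\begin{proof}
Choose $\Iw\subset P_{\bar\ell}$. It has index prime to $p$ and acts transitively on $P_{\bar\ell}/P_\ell$. By Shapiro's lemma and transfer, we may replace the two groups by $\Iw$ and $\Iw\cap P_\ell$. We may then assume that $M$ is a character.

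The space $\mathfrak L^*$ has $h-1$ basis vectors with first coordinate $1$ and $h-1$ with first coordinate $-1$. Passing to $\Iw\cap P_\ell$ removes the second set. The weights of $\Lambda^*\mathfrak L^*\otimes M$ have first coordinate in $[-2(h-1)-c,-c]$ modulo $p-1$. So a monomial can be $T(\F_p)$-invariant only if $c=0$ and it contains all of the first set and none of the second. The invariant Chevalley--Eilenberg complexes of the two groups therefore agree, and they vanish if $c\ge1$.
\end{proof}

\section{The Drinfeld space}\label{sec:dr}

In this section we construct a line bundle on a model of projective space, and show that its compactly supported cohomology on the Drinfeld space is small.

\begin{Conv}
In this section and the next, $n\ge2$, $j\ge1$ and $p>2n+2j$. We put $d=n-1$, $k=j(p-1)$, $V=\Z_p^n$ and $K=\GL(V)$. We write $\mathcal F/p^\infty=\mathcal F\otimes\Q_p/\Z_p$, and use the notation of Appendix \ref{app}.
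\end{Conv}

\begin{Not}
For a non-zero summand $W\subset V$, let $I$ be the ideal of the $\F_p$-points of the $\Z_p$-scheme $\PP(W)$, and let $b\colon\mathfrak P_W\to\PP(W)$ be its blow-up. Define
\[
\mathcal K=\Omega^d_{\PP(V)}(k)=\OO(k-n)\otimes\det V^*,\qquad \mathcal M=I^j\cdot b^*\mathcal K .
\]
We use the same letters for the restrictions of these line bundles along $W\subset V$.

For $S\subset\{1,\dots,d\}$, let $P_S\subset K$ be the stabilizer of the standard flag with ranks in $S$. Let $W_S$ be the smallest member of this flag, with $W_\emptyset=V$, and put $\mathfrak P_S=\mathfrak P_{W_S}$.
\end{Not}

\begin{Prop}\label{prop:coh}
Let $R^i_S=R\Gamma(P_S,R\Gamma(\mathfrak P_S,\Omega^i_{\log}\otimes\mathcal M/p^\infty))$. Then $R^i_S=0$ for $i\ge1$, and $R^0_S\to R^0_{S\cup\{1\}}$ is an equivalence.
\end{Prop}

\begin{proof}
There is nothing to prove if $1\in S$. So let $P=P_S$, and let $W=W_S$ have rank $h\ge2$.

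Near an $\F_p$-point we have $I=(p,t_2,\dots,t_h)$. The blow-up has one smooth chart with coordinates $t_a/p$, and charts with coordinates $t_a,y,t_c/t_a$ subject to $t_ay=p$. So it is strictly semistable, and $\Omega^1_{\log}=I^{-1}b^*\Omega^1$. For the blow-up of a regular point of codimension $h$, the derived image of $I^m\OO$ is $I^m$ if $m\ge0$, and is $\OO$ if $-h<m\le0$. Therefore
\begin{equation}\label{eq:push}
Rb_*(\Omega^i_{\log}\otimes\mathcal M)=I^{\max(j-i,0)}\,\Omega^i\otimes\mathcal K .
\end{equation}

Let $P'\subset P''\subset P$ be the stabilizers of $\ell$ and $\bar\ell$, so that $P'=P_{S\cup\{1\}}$. We claim:
\begin{itemize}
\item[(a)] $R\Gamma(P,R\Gamma(\PP(W/p),\mathcal K\otimes\Omega^i(-a(p-1))))=0$ for $1\le i<h$ and $a\in\{0,i\}$.
\item[(b)] $R\Gamma(P'',\mathcal K_{\bar\ell}\otimes M)=0$ if $M$ is a subquotient of $(\Omega^1_{\bar\ell})^{\otimes c}$ with $1\le c\le j$.
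\item[(c)] $R\Gamma(P'',\mathcal K_{\bar\ell})\to R\Gamma(P',\mathcal K_{\bar\ell})$ is an equivalence.
\end{itemize}

Write $P=U\rtimes(\GL(W)\times L)$ with $U=\Hom(V/W,W)$. The group $U$ acts trivially on all the coefficients. By Hochschild--Serre, it suffices to prove the claims for $\GL(W)$, $P_{\bar\ell}$ and $P_\ell$ after tensoring with
\[
N=H^*(U,\F_p)=(\Lambda^*W^*/p)^{\otimes(n-h)}.
\]
The weights of $N$ have all coordinates in $[0,n-h]$, and $\mathcal K$ has weight $(k-n+1,1,\dots,1)$. So the weights of $\mathcal K\otimes N$ have first coordinate $k-(h-1)-r$ with $0\le r\le n-h$. Claims (b) and (c) now follow from Lemma \ref{lem:para}, as $n-h+j<p-2h+1$.

For (a) we apply Lemma \ref{lem:link}. In its notation,
\[
x_1=(j-a)(p-1)-r-i,\qquad 1\le x_b\le n\quad(b\ge2).
\]
Since $r+i\le n-1$ and $2n-2<p-1$, the inequalities there force $\min(0,j-a)\le\eta\le j-1$. Thus $x_1+\eta$ is congruent modulo $p$ to
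\[
a-j-r-i+\eta\in[-(j+n-1),-1].
\]
As $p>2n+j$, no such integer lies in $\{0,\dots,h-1\}+p\Z$. This proves (a).

At the point $\bar\ell$ we have $I^m/I^{m+1}=\Sym^m(I/I^2)$. This contains the line spanned by $p^m$, and the quotient is filtered by the modules $\Sym^c\Omega^1_{\bar\ell}$ with $1\le c\le m$. The group $P$ permutes the $\F_p$-points transitively. For $i\geq1$, the vanishing of $R^i_S$ therefore follows from \eqref{eq:push}, claim (a) with $a=0$, and claim (b).

For $i=0$, we show by induction on $m\le j$ that evaluation at $\ell$ gives an equivalence
\[
R\Gamma(P,R\Gamma(\PP(W),I^m\mathcal K/p^\infty))\longrightarrow R\Gamma(P',p^m\mathcal K_\ell/p^\infty).
\]
The case $m=0$ may be checked modulo $p$. The Frobenius vector field $\sum z_a^p\,\partial/\partial z_a$ is a $\GL(W)$-invariant section of the tangent bundle of $\PP(W/p)$ twisted by $\OO(p-1)$. Its zero scheme is the reduced set of $\F_p$-points, and its Koszul complex has terms $\Omega^i(-i(p-1))$. By (a) with $a=i$, restriction identifies the source with $R\Gamma(P'',\mathcal K_{\bar\ell})$. Now apply (c).

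For the inductive step we must treat the map
\[
R\Gamma(P'',\Sym^m(I/I^2)\otimes\mathcal K_{\bar\ell})\to R\Gamma(P',p^m\mathcal K_\ell/p^{m+1}\mathcal K_\ell).
\]
By (b) we may replace $\Sym^m(I/I^2)$ by the line spanned by $p^m$, and the map is then the one in (c).
\end{proof}

\begin{Thm}\label{thm:drinfeld}
The groups $H^*_c([\mathcal H/K],\mathcal M^+/p^\infty)$ are killed by $\varpi^d\mm_C$.
\end{Thm}

\begin{proof}
Put $\mathcal F=\mathcal M^+/p^\infty$, a sheaf on $\PP=\PP(V)_C$, and let $\jmath\colon\mathcal H\to\PP$ be the inclusion. We use Orlik's resolution of the boundary \cite{Orl}. Let
\[
\pi_S\colon K\times^{P_S}\PP(W_S)_C\to\PP
\]
be the natural map. It is a closed immersion into $(K/P_S)\times\PP$ followed by the projection, so $\pi_{S*}$ is exact, and its stalks are locally constant functions on the fibres. The complex
\[
0\to\jmath_!\jmath^*\mathcal F\to\mathcal F\to\bigoplus_{|S|=1}\pi_{S*}\pi_S^*\mathcal F\to\bigoplus_{|S|=2}\pi_{S*}\pi_S^*\mathcal F\to\cdots
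\]
is exact. This is clear on $\mathcal H$. At a geometric point $z\notin\mathcal H$, the stalk is the augmented complex of locally constant cochains on the poset of proper summands $W$ with $z\in\PP(W)$. This poset has a least element, which supplies a contraction.

So $R\Gamma_c([\mathcal H/K],\mathcal F)$ is the total fibre of the cube
\[
S\longmapsto R\Gamma([\PP(W_S)_C/P_S],\mathcal F)=R\Gamma(P_S,R\Gamma(\mathfrak P_{S,\OO_C},R\spe_*\mathcal F)).
\]
Filter the whole cube by the canonical truncations of $R\spe_*\mathcal F$. By \eqref{eq:junk}, the $i$th graded cube is an extension of two cubes. This extension is functorial in $S$, because its first term is the maximal divisible subsheaf. The first cube is $R^i_S\otimes_{\Z_p}\OO_C$, whose total fibre is zero by Proposition \ref{prop:coh}. The second comes from a diagram of sheaves killed by $\varpi$, and by $\mm_C$ if $i\ge d$. Thus each of the degrees $i=0,\dots,d-1$ costs one factor of $\varpi$, and the others contribute almost zero modules.
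\end{proof}

\section{The Lubin--Tate space}\label{sec:lt}

We now carry Theorem \ref{thm:drinfeld} across the equivalence $\mathcal Y=[X/G]\simeq[\mathcal H/K]$ of Theorem \ref{thm:towers}. The first task is to compare the two lattices $\OO(1)^+$ and $\omega^+$ in the same line bundle. The bound $g\le1/(p-1)$ in the next proof is due to Fargues \cite{Far}.

\begin{Lem}\label{lem:metric}
At a rank one point of $X_\infty$, write $\OO(1)^+=p^g\omega^+$ and $I\OO^+=p^\tau\OO^+$. Then $|(p-1)g+\tau-1|\le1/(p-1)$.
\end{Lem}

\begin{proof}
The point gives a formal group $H$ over the ring of integers of a complete algebraically closed field. Choose a coordinate $t$ on $H$. For $\lambda\in V^*=\Hom(H,\widehat{\mathbb G}_m)$ write $\lambda(t)=1+a(\lambda)t+\cdots$, so that $g=\min_\lambda v(a(\lambda))$.

Let $x$ be a non-zero torsion point of maximal valuation $m$. It has order $p$, so there is a $\lambda$ with $\lambda(x)=\zeta_p$. Since $\log\lambda=a(\lambda)\log_H$, all zeros of $\lambda-1$ are torsion points. Hence $(\lambda-1)/t$ has no zero of valuation greater than $m$, and its Newton polygon gives $v(\lambda(x)-1)\ge v(a(\lambda))+m$. Thus
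\begin{equation}\label{eq:g}
g+m\le\frac1{p-1}.
\end{equation}

There is a sublattice $\Lambda\subset V^*$ of index $p$ with $\min_{\lambda\in\Lambda}v(a(\lambda))=g+\tau$. Indeed, if our point of $\PP$ reduces to an $\F_p$-point, take the forms vanishing there; otherwise any $\Lambda$ will do. By duality $\Lambda=\Hom(H/N,\widehat{\mathbb G}_m)$ for a subgroup $N$ of order $p$. The isogeny $H\to H/N$ is $\prod_{y\in N}(t+_Hy)$, whose derivative at $0$ has valuation at most $(p-1)m$. Applying \eqref{eq:g} to $H/N$ gives $g+\tau\le(p-1)m+1/(p-1)$. Applying it to $H$ then gives
\[
pg+\tau\le1+\frac1{p-1}.
\]

Conversely, the coefficient of $t^p$ in $\lambda\circ[p]=\lambda^p$ shows that $a(\lambda)^p\equiv v_1a(\lambda)\pmod p$. So any two values $a,a'$ satisfy $v(a^pa'-aa'^p)\ge1+g$. The ideal $I$ is generated by $p$ and the forms $z^pz'-zz'^p$ in the normalized coordinates $z=a/p^g$. Hence $\tau\ge1-pg$. The lemma follows from these two bounds and $0\le g\le1/(p-1)$.
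\end{proof}

\begin{Not}
Let $\Theta$ be the top exterior power of the tangent bundle of $\Spf A$ over $\mathbb W$. For rational $0<\eps<1$ let
\[
\mathfrak B_\eps=\Spf\OO_C\langle u_1/p^\eps,\dots,u_d/p^\eps\rangle,
\]
with generic fibre $B_\eps\subset X$. As $G$ preserves the maximal ideal of $A$, it acts on $\mathfrak B_\eps$ and fixes the origin $o$ of the special fibre.
\end{Not}

The next lemma is an integral form of Faltings's comparison between his extension and the Hodge--Tate sequence; compare \cite{Fal99}.

\begin{Lem}\label{lem:class}
There are a class $e\in H^d(\mathcal Y,\Omega^{d,+}_{\PP})$ and a map $\iota\colon\Omega^{d,+}_{\PP}\to\Theta^+$ with the following property. The image of $\iota(e)$ in
\[
H^d(B_\eps,\Theta^+[1/p])\cong(\Theta\otimes\Omega^d)(B_\eps)=\OO(B_\eps)
\]
is $\varpi^n$ times a unit of $\OO_C$.
\end{Lem}

\begin{proof}
Let $(S,S^+)$ be affinoid perfectoid over $X$, and let $\xi$ generate the kernel of $A_{\inf}(\OO_C)\to\OO_C$. Evaluate the covariant Dieudonn\'e crystal of $H$ on the square-zero thickening $A_{\inf}(S^+)/\xi^2\to S^+$. Let $F$ be the preimage of the Hodge filtration, and put $\mathcal E=F/\xi F$. This gives an extension of sheaves on $\mathcal Y$,
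\[
0\to\xi\,(\Lie H)^+\to\mathcal E\to\omega_{H^\vee}^+\to0 .
\]
By Grothendieck--Messing theory \cite{Mes}, $\Hom(\omega_{H^\vee},\Lie H)$ is the tangent bundle of $\Spf A$, and splittings of this extension correspond to lifts of $A\to S^+$ to $A_{\inf}(S^+)/\xi^2$.

With $T_i=1+u_i$, local lifts are given by $T_i\mapsto[T_i^\flat]$. Also $[\underline\zeta]-1\equiv\varpi\xi\pmod{\xi^2}$ up to a unit. So, on $X$ and up to a unit, the class of the extension is
\begin{equation}\label{eq:kappa}
\kappa=\varpi\sum_{i=1}^d c_i\otimes T_i\frac{\partial}{\partial T_i},
\end{equation}
where $c_i$ is the Kummer class of $T_i$ and we have trivialized $\xi$.

The construction of $\mathcal E$ is functorial in the $p$-divisible group. Homomorphisms $\Q_p/\Z_p\to H$ and $H\to\mu_{p^\infty}$ therefore give maps
\[
V\otimes\OO^+\xrightarrow{\ \alpha\ }\mathcal E\longrightarrow V\otimes\OO^+ .
\]
Their composite is $\log[\underline\zeta]/\xi$, which is $\varpi$ times a unit. The map $\alpha$ lifts the Hodge--Tate map to $\omega_{H^\vee}^+$. So after inverting $p$ it identifies our extension with the tautological sequence
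\begin{equation}\label{eq:euler}
0\to\OO(-1)^+\to V\otimes\OO^+\to\mathcal Q^+\to0 ,
\end{equation}
and integrally it maps $\OO(-1)^+$ into $\xi(\Lie H)^+$.

We claim that $\det\alpha$ is $\varpi$ times a unit. Its valuation lies in $[0,n/(p-1)]\subset[0,1)$. With the Tate twists restored, the construction is defined over $\mathbb W[1/p]$. By Theorem \ref{thm:towers}(3), $\det\alpha$ is thus $\log[\underline\zeta]/\xi$ times a nowhere vanishing analytic function on the open ball over $\mathbb W[1/p]$. Such a function has constant valuation, equal to an integer. This proves the claim.

Now $\Omega^{d,+}_\PP=\OO(-n)^+\otimes\det V^*$ and $\Theta^+=(\xi(\Lie H)^+)^{\otimes n}\otimes\det\mathcal E^*$. Under the rational identification given by $\alpha$, the last two paragraphs show that $\varpi\,\Omega^{d,+}_\PP\subset\Theta^+$. Let $\iota$ be multiplication by $\varpi$, and let $e$ be the $d$th power of the class of \eqref{eq:euler} in $H^1(\mathcal Y,\Omega^{1,+}_\PP)$. Rationally $\iota(e)=\varpi\kappa^d$. By \eqref{eq:kappa} and Theorem \ref{thm:bms}, its image is $d!\,\varpi^{d+1}$ up to a unit. Finally, $d<p$.
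\end{proof}

\begin{Thm}\label{thm:vanish}
Let $\mm$ be the maximal ideal of $A$. Then $H^*(G,H^n_\mm(\omega^k))=0$.
\end{Thm}

\begin{proof}
\emph{Step 1: the bound from the Drinfeld side.} Let $\mathcal N=\omega^{k,+}\otimes\Omega^{d,+}_\PP$. At rank one points
\[
\mathcal M^+=p^{kg+j\tau}\mathcal N=p^{j((p-1)g+\tau)}\mathcal N .
\]
By Lemma \ref{lem:metric}, the exponent stays in an interval of length $2j/(p-1)$. So for any rational $c>2j/(p-1)$, multiplication by $p^c$ on $\mathcal N/p^\infty$ factors through $\mathcal M^+/p^\infty$. By Theorem \ref{thm:drinfeld},
\begin{equation}\label{eq:killed}
p^{(d+2j)/(p-1)}\mm_C\cdot H^*_c(\mathcal Y,\mathcal N/p^\infty)=0 .
\end{equation}

\emph{Step 2: supports.} Let $Z_\eps\subset B_\eps$ be the preimage of $o$ under specialization. It is closed in $X$, being the complement of the open sets $U_i=\{|u_i|\ge|p^\eps|\}$. As $\eps\to0$, the $Z_\eps$ are cofinal among quasi-compact closed subsets of $X$. Put
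\[
\Gamma_\eps(\mathcal F)=R\Gamma_{Z_\eps}(X,\mathcal F)=R\Gamma_o(\mathfrak B_\eps,R\spe_*\mathcal F).
\]
Then $H_c^*(\mathcal Y,\mathcal F)=\colim_\eps H^*(G,\Gamma_\eps(\mathcal F))$.

The local cohomology of $\omega^k/p^\infty$ on $\mathfrak B_\eps$ at $o$ is concentrated in degree $d$. After trivializing $\omega$ over $A$, it is
\[
M_\eps=\bigoplus_{a\in\Z_{>0}^d}(C/p^{|a|\eps}\OO_C)\,u^{-a}.
\]
Similarly $M=H^n_\mm(\omega^k)\otimes_{\mathbb W}\OO_C=\bigoplus_a(C/\OO_C)u^{-a}$. For $\eps'<\eps$ we have the evident surjections $M_\eps\to M_{\eps'}\to M$. They are $G$-equivariant, because under the residue pairings they are adjoint to restriction of sections of $\omega^{-k}\otimes\Omega^d$. The map $\colim M_\eps\to M$ is an almost isomorphism.

\emph{Step 3: a map to compactly supported cohomology and back.} Let $\mathcal F=\omega^{k,+}\otimes\Theta^+/p^\infty$. In the derived category of discrete $G$-modules we have maps
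\begin{equation}\label{eq:chain}
M_\eps[-2d]\to\Gamma_\eps(\omega^{k,+}/p^\infty)[-d]\xrightarrow{\ e\ }\Gamma_\eps(\mathcal N/p^\infty)\xrightarrow{\ \iota\ }\Gamma_\eps(\mathcal F).
\end{equation}
Let $\psi_\eps\colon M_\eps\to H^{2d}\Gamma_\eps(\mathcal F)$ be the map induced on $H^{2d}$. The first map in \eqref{eq:chain} sends $cu^{-a}$ to the class of the \v Cech cocycle $cu^{-a}$ for the cover $\{U_i\}$ of $X\setminus Z_\eps$. The $\psi_\eps$ are therefore compatible as $\eps$ decreases.

Zariski local cohomology on $\mathfrak B_\eps$ vanishes above degree $d$. So by \eqref{eq:junk}, $\Gamma_\eps(\mathcal F)$ is almost concentrated in degrees at most $2d$, and $H^{2d}\Gamma_\eps(\mathcal F)$ is almost isomorphic to
\[
H^d_o(\mathfrak B_\eps,\omega^k\otimes\Theta\otimes\Omega^d_{\mathfrak B_\eps}/p^\infty).
\]
Since $\Theta\otimes\Omega^d_{\mathfrak B_\eps}=p^{-d\eps}\OO$, this module is isomorphic to $M_\eps$. By Lemma \ref{lem:class}, $\psi_\eps$ then becomes multiplication by $\varpi^np^{d\eps}$, up to a unit. Passing to the colimit, we obtain an almost surjective map
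\[
\psi\colon\colim M_\eps\to Q=\colim H^{2d}\Gamma_\eps(\mathcal F)
\]
whose kernel is killed by $\varpi^n\mm_C$. The kernel of $H^s(G,\psi)$ is thus also killed by $\varpi^n\mm_C$.

\emph{Step 4: conclusion.} Let $y\in H^s(G,\colim M_\eps)$. It comes from some $M_\eps$, so by \eqref{eq:chain} it gives a class in $H^{s+2d}_c(\mathcal Y,\mathcal N/p^\infty)$. Apply $\iota$ and truncate to the top degree. In the almost category, the result is $\psi(y)\in H^s(G,Q)$. By \eqref{eq:killed} and Step 3,
\[
H^s(G,M)=H^s(G,H^n_\mm(\omega^k))\otimes_{\mathbb W}\OO_C
\]
is killed by $p^c$ for every rational $c>(2n+2j-1)/(p-1)$. As $p>2n+2j$, we may take $c<1$. A non-zero torsion $\mathbb W$-module contains $\mathbb W/p$, so its base change contains $\OO_C/p$, which is not killed by $p^c$. The theorem follows.
\end{proof}

\section{Picard groups}\label{sec:pic}

In this section we write $\Ext^{s,t}(M)=\Ext^{s,t}_{E_*E}(E_*,M)$.

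\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $k=j(p-1)$. After extending scalars to $\mathbb W$, the module $(E_n)_{2k}/I_n^\infty$ is $H^n_\mm(\omega^k)$. So the first statement is Theorem \ref{thm:vanish}.

For the second, use the chromatic resolution
\[
0\to E_*\to M^0\to\dots\to M^n\to0,\qquad M^m=v_m^{-1}E_*/I_m^\infty .
\]
By the change of rings theorems \cite{HS,Dev}, for $m\geq1$ the group $\Ext^{s,2k}(M^m)$ is the Galois invariant part of $H^s(\mathbb S_m,(E_m)_{2k}/I_m^\infty)$. This vanishes for $2\le m\le n$, by the first statement at height $m$. For $m=0$ we get zero, since $k\ne0$. For $m=1$ we get $H^s(\Z_p^\times,\Q_p/\Z_p(k))$. As $0<j<p$, this is $\Z/p$ for $s=0$ and zero otherwise.
\end{proof}

\begin{Rem}\label{rem:picss}
Suppose that $p>n+1$, and let $\mathcal C$ be $\Dper$ or $\Sp_n$. By \cite[Section 5]{Hea} and \cite[Proposition 3.4.2, Theorem 3.4.3]{MS} respectively, there is a convergent descent spectral sequence whose terms contributing to $\Pic(\mathcal C)$ are
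\[
E_2^{0,0}=\Z/2,\qquad E_2^{1,1}=\Z,\qquad E_2^{s,s}=\Ext^{s,s-1}(E_*)\quad(s\ge2).
\]
The generators of the first two detect $\Sigma\unit$ and $\Sigma^2\unit$. Moreover, $\Ext^{s,t}(E_*)=0$ unless $2p-2$ divides $t$ and $s\le n^2+n$ \cite[Theorem 5.1]{HS}.
\end{Rem}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Condition \eqref{eq:range} is equivalent to $p\ge n+\sqrt{2n^2-n+1}$, so it holds if $p>(1+\sqrt2)n$. It implies that $p$ is odd and $p>2n$. In particular, Remark \ref{rem:picss} applies. For $n=1$ the groups $E_2^{s,s}$ with $s\geq 2$ vanish by that remark, so let $n\ge2$.

A non-zero $E_2^{s,s}$ with $s\ge2$ has $s=2j(p-1)+1\le n^2+n$ for some $j\ge1$. By \eqref{eq:range} we get $2j<p-2n+1$. Both sides are even, so $p>2n+2j$. Theorem \ref{thm:B} now shows that $E_2^{s,s}=0$ after all. Hence $\Pic(\mathcal C)$ is generated by $\Sigma\unit$, which has infinite order.
\end{proof}

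\section{The prime $p=n+1$}\label{sec:small}

In this section $p$ is odd and $n=p-1$. The category $\mathcal D=\Dper$ does not depend on the choice of $E$ \cite[Section 4]{Hea}, so we take $E=E_n$. We write $P$ for the periodification functor, so that a class in $\Ext^{s,s}(E_*)$ gives an endomorphism of $\unit=P(E_0)$. We fix a subgroup $C_p\subset\mathbb S_n$ of order $p$. Let $r$ denote the derived tensor product with $E_*/I_n$, regarded as a functor to complexes of $\mathbb S_n$-modules.

\begin{Lem}\label{lem:y}
For some $N>0$ there is a class $y\in\Ext^{2N,2N}(E_*)$ which factors through a shift of an $I_n$-power torsion comodule, and whose image in $H^{2N}(C_p,E_{2N}/I_n)$ is non-zero.
\end{Lem}

\begin{proof}
The class $\beta_1\in\Ext^{2,2p(p-1)}(E_*)$ has non-zero image in $H^2(C_p,E_*/I_n)$ \cite[Section 6.4]{Rav}, and hence so do all of its powers. For $m<n$ we have $\Ext^{s}(M^m)=0$ when $s>m^2$ \cite[Theorem 6.2.10]{Rav}. By the chromatic resolution, some power $\beta_1^{N_0}$ is therefore of the form $\delta(z)$. Here $z\in\Ext^{2N_0-n}(E_*/J)$ for an invariant regular ideal $J$ of length $n$, and $\delta$ is the connecting map.

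For large $m$, the element $w=v_n^{p^m}$ is a comodule automorphism of $E_*/J$, of some degree $2q$. The difference between $r(w)$ and the scalar $v_n^{p^m}$ is zero on the homology of the bounded complex $r(E_*/J)$, so it is nilpotent. After increasing $m$ we may assume that it is zero. Choose $N=aq\ge N_0$, and put
\[
y=\beta_1^{N-N_0}\,\delta\bigl(w^{-a(p^2-p-1)}z\bigr).
\]
This has bidegree $(2N,2N)$, and $r(y)$ is a unit multiple of $r(\beta_1^N)$.
\end{proof}

The following proof adapts the twisting construction of \cite{GHMR}.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\rho_*$ be the functor forgetting the coaction. It is conservative and symmetric monoidal, and it preserves colimits. Let $L$ be the smashing localization of $\mathcal D$ away from $P(E_0/I_n)$. For $y$ as in Lemma \ref{lem:y} we have $\rho_*y=0$ and $Ly=0$. So $u=1+y$ is an automorphism of $\unit$ which becomes the identity under both $\rho_*$ and $L$.

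Let $\mathbb G_n$ be the extended stabilizer group, and let $\mathbb G_n\to\Z_p$ be the reduced determinant. Through it, the ring of continuous functions $C(\Z_p,E_0/J)$ is a comodule algebra for every open invariant ideal $J$. Put
\[
B=\lim_JP(C(\Z_p,E_0/J)),\qquad\hat\unit=\lim_JP(E_0/J).
\]
These are commutative algebras in $\mathcal D$. Translation by $1$ gives an automorphism $\psi$ of $B$ with $B^{h\Z}\simeq\hat\unit$. The object $P(E_0/I_n)$ is dualizable, and tensoring with it makes both towers pro-constant. So $r(\hat\unit)\simeq r(\unit)$ and $r(B)\simeq C(\Z_p,E_*/I_n)$. It follows that
\[
\mathcal D\simeq\mathrm{Mod}(\hat\unit)\times_{\mathrm{Mod}(L\hat\unit)}\mathrm{Mod}(L\unit)
\]
as symmetric monoidal categories: the unit and counit of the evident adjunction become equivalences under the jointly conservative functors $L$ and $r$.

Let $\unit_u$ be the unit with $\Z$ acting through $u^{-1}$, and put
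\[
\hat X_u=(B\otimes\unit_u)^{h\Z}\simeq\mathrm{fib}(\psi-u\colon B\to B).
\]
The product $\hat X_u\otimes_{\hat\unit}\hat X_{u^{-1}}\to\hat\unit$ is an equivalence, because $\rho_*\unit_u$ has trivial action. Likewise $L\hat X_u\simeq L\hat\unit$. Gluing $\hat X_u$ to $L\unit$ gives an invertible $X\in\mathcal D$ with $LX\simeq L\unit$ and $r(X)\simeq r(\hat X_u)$.

Suppose that $X\simeq\unit$. As $p\nmid n$, some central element $\gamma\in1+p\Z_p$ acts on $r(B)$ as $\psi$. It acts trivially on $r(\unit)$. The map $i\colon r(X)\to r(B)$ commutes with $\gamma$, so $\psi i\simeq i$ as maps of complexes of $C_p$-modules. By construction $\psi i\simeq r(u)i$, and hence $r(y)i\simeq0$. On homology, $i$ is the inclusion of the constant functions. So the $C_p$-equivariant evaluation at $0\in\Z_p$ splits $i$. Thus $r(y)$ restricts to zero on $C_p$, contradicting Lemma \ref{lem:y}.

So $X$ is a non-trivial element of the kernel of $\Pic(\mathcal D)\to\Pic(L\mathcal D)$. The image of this homomorphism is infinite, since the suspensions of the unit are distinct even rationally. Therefore $\Pic(\mathcal D)$ is not cyclic.
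\end{proof}

\appendix
\section{Results from $p$-adic geometry}\label{app}

This appendix fixes notation and states the results used in Sections \ref{sec:dr} and \ref{sec:lt}. None of it is new.

\begin{Not}
Let $\mathbb W=W(\overline\F_p)$, and let $C$ be the completed algebraic closure of $\mathbb W[1/p]$, with valuation $v(p)=1$ and maximal ideal $\mm_C\subset\OO_C$. ``Almost'' refers to $\mm_C$. We choose powers $p^c$ for $c\in\Q$. We also choose a compatible system $\underline\zeta$ of primitive $p$-power roots of unity, which trivializes Tate twists. We put $\varpi=\zeta_p-1$, so that $v(\varpi)=1/(p-1)$.

On a rigid space over $C$, $\OO^+$ is the completed integral structure sheaf on the pro-\'etale site. For a vector bundle $\mathcal L$ on a formal model, $\mathcal L^+$ is its pullback to an $\OO^+$-module. The sheaf $\mathcal L^+/p^\infty$ is \'etale, and its formation commutes with restriction to closed subspaces.

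If a profinite group $\Gamma$ acts continuously on $Y$, then \'etale sheaves on $[Y/\Gamma]$ are equivariant sheaves in the sense of \cite[Section 2]{Sch18}. For $Y$ quasi-compact and separated, $R\Gamma(Y,\mathcal F)$ is a complex of discrete $\Gamma$-modules, and its derived invariants are $R\Gamma([Y/\Gamma],\mathcal F)$.
\end{Not}

\begin{Thm}[Scholze, Bhatt--Morrow--Scholze, \v Cesnavi\v cius--Koshikawa]\label{thm:bms}
Let $\mathfrak X$ be a smooth or strictly semistable $p$-adic formal scheme over $\OO_C$, of relative dimension at most $d$. Let $\spe$ be the projection from the pro-\'etale site of its generic fibre to its Zariski site. There is a functorial multiplicative isomorphism
\[
R^i\spe_*\OO^+[1/p]\cong\Omega^i_{\mathfrak X,\log}[1/p]
\]
sending the Kummer class of a unit $T$ to $d\log T$. The map from $R^i\spe_*\OO^+$ to this sheaf has image $\Omega^i_{\mathfrak X,\log}$. Its kernel is killed by $\varpi$, and by $\mm_C$ if $i>d$.
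\end{Thm}

\begin{Rem}
See \cite[Proposition 3.23, Lemma 3.24]{Sch13}, \cite[Theorem 8.3]{BMS} and \cite[Section 3 and Theorem 4.11]{CK}. The last two references state the result using the d\'ecalage functor, for which $H^i(L\eta_\varpi\mathcal C)\cong H^i(\mathcal C)/H^i(\mathcal C)[\varpi]$. We use it through the resulting exact sequences
\begin{equation}\label{eq:junk}
0\to\Omega^i_{\mathfrak X,\log}/p^\infty\to R^i\spe_*(\OO^+/p^\infty)\to\mathcal T^i\to0 .
\end{equation}
Here $\mathcal T^i$ is the torsion subsheaf of $R^{i+1}\spe_*\OO^+$. It is killed by $\varpi$, and by $\mm_C$ if $i\ge d$.
\end{Rem}

\begin{Not}
Let $A=\mathbb W[[u_1,\dots,u_d]]$ be the Lubin--Tate ring of height $n=d+1$, with its action of $G=\mathbb S_n$. Let $H$ be the universal deformation, and let $\omega=(\Lie H)^{-1}$. Let $X$ be the generic fibre of $\Spf A$ over $C$, an open unit ball. Let $X_\infty\to X$ be the $K$-torsor of trivializations $T_pH\cong V$, where $V=\Z_p^n$ and $K=\GL(V)$.

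The Drinfeld space $\jmath\colon\mathcal H\subset\PP=\PP(V)_C$ is the complement of the rational hyperplanes. For $\mathcal Y=[X/G]$ or $[\mathcal H/K]$, we define $H^*_c(\mathcal Y,-)$ as the colimit of the cohomology with supports in quasi-compact closed subsets. The complement of $\mathcal H$ is the intersection of its quasi-compact open neighbourhoods, so $H^*_c([\mathcal H/K],\mathcal F)=H^*([\PP/K],\jmath_!\mathcal F)$.
\end{Not}

\begin{Thm}\label{thm:towers}
\leavevmode
\begin{enumerate}
\item On $X_\infty$ the Hodge--Tate sequence
\[
0\to(\Lie H)^+\to V\otimes\OO^+\to\omega^+_{H^\vee}\to0
\]
is exact after inverting $p$. It defines a $K$-equivariant map $X_\infty\to\PP$ under which $\OO(1)^+[1/p]=\omega^+[1/p]$. A section $\lambda\in V^*=\Hom(H,\mu_{p^\infty})$ corresponds to $d\log\lambda$.
\item This map is a pro-\'etale $G$-torsor over $\mathcal H$. Hence $[X/G]\simeq[\mathcal H/K]$.
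\item On the generic fibre of $\Spf A$ over $\mathbb W[1/p]$ we have $\Lambda^nT_pH\cong\Z_p(1)$.
\end{enumerate}
\end{Thm}

Parts (1) and (2) are due to Faltings and Fargues \cite{Fal02,Far}, in the form given by Scholze--Weinstein \cite[Sections 7.1 and 7.2]{SW}; see also \cite[Theorem 3.9.1]{BSSW}. For (3), see \cite{Str} and \cite[Section 2]{Wei}.

\begin{thebibliography}{BMR+}
\bibitem[BMR+]{BMR} T.~Barthel, L.~Mann, R.~Ray, T.~Schlank, A.~Senger, J.~Weinstein, X.~Zhou, \emph{On the chromatic splitting conjecture in coheight 1}, arXiv:2611.27879.
\bibitem[BMS]{BMS} B.~Bhatt, M.~Morrow, P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).
\bibitem[BR]{BR} D.~Barnes, C.~Roitzheim, \emph{Monoidality of Franke's exotic model}, Adv. Math. 228 (2011).
\bibitem[BSS]{BSS} T.~Barthel, T.~Schlank, N.~Stapleton, \emph{Chromatic homotopy theory is asymptotically algebraic}, Invent. Math. 220 (2020).
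\bibitem[BSSW]{BSSW} T.~Barthel, T.~Schlank, N.~Stapleton, J.~Weinstein, \emph{On the rationalization of the $K(n)$-local sphere}, arXiv:2402.00960.
\bibitem[CK]{CK} K.~\v Cesnavi\v cius, T.~Koshikawa, \emph{The $A_{\inf}$-cohomology in the semistable case}, Compos. Math. 155 (2019).
\bibitem[CO]{CO} W.~Casselman, M.~S.~Osborne, \emph{The $\mathfrak n$-cohomology of representations with an infinitesimal character}, Compos. Math. 31 (1975).
\bibitem[CZ]{CZ} D.~Culver, N.~Zhang, \emph{Exotic Picard groups and chromatic vanishing via the Gross--Hopkins duality}, arXiv:2203.09455.
\bibitem[Dev]{Dev} E.~Devinatz, \emph{Morava's change of rings theorem}, Contemp. Math. 181 (1995).
\bibitem[DL]{DL} A.~Dotto, B.~V.~Le Hung, \emph{Cohomology of $p$-adic Chevalley groups}, arXiv:2507.13500.
\bibitem[Fal99]{Fal99} G.~Faltings, \emph{Integral crystalline cohomology over very ramified valuation rings}, J. Amer. Math. Soc. 12 (1999).
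\bibitem[Fal02]{Fal02} G.~Faltings, \emph{A relation between two moduli spaces studied by V.~G.~Drinfeld}, Contemp. Math. 300 (2002).
\bibitem[Far]{Far} L.~Fargues, A.~Genestier, V.~Lafforgue, \emph{L'isomorphisme entre les tours de Lubin--Tate et de Drinfeld}, Progr. Math. 262, 2008.
\bibitem[Fra]{Fra} J.~Franke, \emph{Uniqueness theorems for certain triangulated categories possessing an Adams spectral sequence}, preprint, 1996.
\bibitem[GHMR]{GHMR} P.~Goerss, H.-W.~Henn, M.~Mahowald, C.~Rezk, \emph{On Hopkins' Picard groups for the prime 3 and chromatic level 2}, J. Topol. 8 (2015).
\bibitem[Hea]{Hea} D.~Heard, \emph{Invertible objects in Franke's comodule categories}, arXiv:2205.07212.
\bibitem[HS]{HS} M.~Hovey, H.~Sadofsky, \emph{Invertible spectra in the $E(n)$-local stable homotopy category}, J. London Math. Soc. 60 (1999).
\bibitem[Jan]{Jan} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.
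\bibitem[KKOS]{KKOS} R.~Kato, Y.~Kawamoto, H.~Okajima, K.~Shimomura, \emph{Generalized Moore spectra and Hopkins' Picard groups for a smaller chromatic level}, arXiv:2111.03291.
\bibitem[Laz]{Laz} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).
\bibitem[Mes]{Mes} W.~Messing, \emph{The crystals associated to Barsotti--Tate groups}, Lecture Notes in Math. 264, 1972.
\bibitem[MS]{MS} A.~Mathew, V.~Stojanoska, \emph{The Picard group of topological modular forms via descent theory}, Geom. Topol. 20 (2016).
\bibitem[Orl]{Orl} S.~Orlik, \emph{The cohomology of period domains for reductive groups over local fields}, Invent. Math. 162 (2005).
\bibitem[Pst]{Pst} P.~Pstr\k{a}gowski, \emph{Chromatic homotopy is algebraic when $p>n^2+n+1$}, arXiv:1810.12250.
\bibitem[Rav]{Rav} D.~Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.
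\bibitem[Sch13]{Sch13} P.~Scholze, \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics 2012.
\bibitem[Sch18]{Sch18} P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem[Str]{Str} M.~Strauch, \emph{Geometrically connected components of Lubin--Tate deformation spaces with level structures}, Pure Appl. Math. Q. 4 (2008).
\bibitem[SW]{SW} P.~Scholze, J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).
\bibitem[Wei]{Wei} J.~Weinstein, \emph{Semistable models for modular curves of arbitrary level}, Invent. Math. 205 (2016).
\end{thebibliography}
\end{document}
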